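\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Theorem \ref{thm:main}}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\theoremstyle{definition}\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cd}{\operatorname{cd}}

\begin{document}

\title{An obstruction to finite-dimensional models of CAT(0) groups by patterns of convex product subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a torsion-free CAT(0) group of geometric dimension 4 which has no proper semisimple action on any finite-dimensional complete CAT(0) space. Hence a CAT(0) group need not act geometrically on a finite-dimensional CAT(0) space, nor on a geodesically complete one. Product subgroups and their diagonals force a self-similar pattern of convex sets, and this pattern requires a new dimension at each of infinitely many scales.
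\end{abstract}

\tableofcontents

\section{Introduction}

A group is called CAT(0) if it acts geometrically, that is, properly discontinuously and cocompactly by isometries, on a proper CAT(0) space. We call such a space a \emph{model} of the group. This paper gives negative answers to two basic questions about the definition. Does every CAT(0) group have a finite-dimensional model? Does every CAT(0) group have a geodesically complete model?

Both properties are common hypotheses. For instance, Bartels and L\"uck \cite{BL} make finite dimension part of their definition of a CAT(0) group. Both properties are also known to hold at large scale: every model has a finite-dimensional boundary \cite{Sw}, and every noncompact model is almost geodesically complete \cite{GO}. Monod and Py \cite{MP} found minimal cocompact spaces inside infinite-dimensional hyperbolic space which are not geodesically complete, but the groups in their construction also act on $\mathbb H^n$.

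The closest earlier results concern the \emph{CAT(0) dimension} of a group, the least dimension of a complete CAT(0) space on which it acts properly by semisimple isometries. Bridson \cite{Br} and Brady and Crisp \cite{BC} found CAT(0) groups of geometric dimension 2 and CAT(0) dimension 3. For actions on cube complexes, arbitrarily large finite gaps were obtained in \cite{J,KO}. Groups of infinite CAT(0) dimension are easy to find if they are allowed to have no proper semisimple action at all, as happens for $BS(1,2)$. To our knowledge, no example was known among CAT(0) groups.

Our starting point is Stadler's solution \cite{St} of Gromov's exercise on branched coverings. He attaches convex product subsets to subgroups by means of the splitting theorem, and arranges them so that their interaction forces a \emph{local} feature, the branching of geodesics, in every model. We use this principle to force a different local feature. The diagonal of a product $Y\times Y$ is a copy of $Y$ enlarged by $\sqrt2$. By matching diagonals of some products with factors of others, one can therefore write \emph{similarities} between convex subsets into a group presentation. Finitely many similarities can be iterated, and then they control the geometry at arbitrarily small scales. This leads to

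\begin{theorem}\label{thm:main}
There exist a torsion-free CAT(0) group $\Ga_0$ of geometric dimension 4 and a nontrivial element $t\in\Ga_0$ which has translation length zero in every isometric action of $\Ga_0$ on a finite-dimensional complete CAT(0) space. In particular, $\Ga_0$ has infinite CAT(0) dimension, and no model of $\Ga_0$ is finite-dimensional or geodesically complete.
\end{theorem}

The general tool behind the example is Theorem~\ref{thm:sim}. It embeds a CAT(0) group with finitely many given similarities into a larger CAT(0) group, all of whose finite-dimensional actions have to respect these similarities.

We apply it to a group containing involutions $s_k^+,s_k^-$, $k\geq0$. Let $A_k^\pm$ be a suitable sublevel set of the displacement function of $s_k^\pm$. One chain of similarities carries the pair $s_k^+,s_k^-$ into a rigid product of a tree and a line, where the two involutions end up at different heights. This forces $A_k^+\cap A_k^-=\emptyset$. If instead we select one involution from each of the first $n$ pairs, another chain carries all of them to the same height. This forces the corresponding $n$ sets to meet. The sets $A_k^\pm$, $k<n$, thus intersect like the facets of an $n$-cube, which is impossible in dimension less than $n$.

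Several ingredients have precedents. Prescribing translation lengths by HNN extensions is a standard device, see \cite{Br}. Intersection patterns of convex sets were used to restrict actions in low dimensions by Farb \cite{F}. Irrational rotations of a lattice appear in the work of Leary and Minasyan \cite{LM}. Our mirror systems are a simple case of Davis' construction \cite{D}, and the substitution in Lemma~\ref{lem:Phi} is in the spirit of Rips \cite{R}.

\section{Preliminaries}

Our general reference is \cite{BH}. All CAT(0) spaces are complete and all actions are isometric. We write $\lambda Y$ for the space $Y$ with its metric multiplied by $\lambda$. A \emph{similarity of ratio} $\lambda$ is a map, not necessarily onto, which multiplies all distances by $\lambda$. The \emph{translation length} of an isometry $h$ is $\ell(h)=\inf_x d(x,hx)$.

\subsection{Dimension}

Following Kleiner \cite{K}, we define the \emph{dimension} of a CAT(0) space as the supremum of the covering dimensions of its compact subsets. In particular, spaces of finite covering dimension are finite-dimensional, and so are finite products of finite-dimensional spaces. An ultralimit of CAT(0) spaces of dimension at most $n$ has dimension at most $n$; see \cite[Lemma 11.1]{L} or \cite[Section 2.1]{CL}.

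\begin{lemma}\label{lem:cube}
Let $A_k^\pm$, $0\leq k<n$, be convex subsets of a CAT(0) space $X$. Suppose that $A_k^+\cap A_k^-=\emptyset$ for each $k$, and that $\bigcap_k A_k^{\sigma_k}\neq\emptyset$ for each choice of signs $\sigma$. Then $\dim X\geq n$.
\end{lemma}

\begin{proof}
Send each vertex $\sigma$ of $[-1,1]^n$ to a point of $\bigcap_kA_k^{\sigma_k}$. Interpolating along geodesics, one variable after another, gives a continuous map $f:[-1,1]^n\to X$. By convexity, the images $C_k^\pm$ of the $k$-th pair of opposite facets lie in $A_k^\pm$, so they are disjoint.

Suppose that the compact image of $f$ has dimension less than $n$. Then it contains partitions between $C_k^+$ and $C_k^-$, $0\le k<n$, with empty intersection \cite[Theorem 1.7.9]{E}. Their preimages are partitions between the opposite facets of the cube. Such partitions always have a common point \cite[Theorem 1.8.1]{E}, a contradiction.
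\end{proof}

\subsection{Displacement profiles and product rigidity}

\begin{definition}
Let a group $H$ act on a CAT(0) space $X$. A finite family $(h_i;\rho_i)_i$ of elements $h_i\in H$ and bounds $\rho_i\geq0$ is \emph{feasible} if for every $\eta>0$ there is a point $x\in X$ with
\[
d(x,h_ix)\leq\rho_i+\eta\qquad\text{for all }i.
\]
The set of feasible families is the \emph{profile} of the action. For a homomorphism $\alpha:\Lambda\to H$, we denote by $\D(\alpha)$ the profile of the resulting action of $\Lambda$. Multiplying all bounds by $\lambda$ gives a set denoted $\lambda\D(\alpha)$.
\end{definition}

Displacement functions are convex. So, for fixed elements $h_i$, the feasible vectors $(\rho_i)$ form a closed convex set, which is stable under increasing the entries. The profile determines translation lengths, and conjugate homomorphisms have the same profile. Passing to a nonempty invariant closed convex subset does not change the profile, because the nearest point projection is equivariant and 1-Lipschitz.

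An action of a discrete group is \emph{evanescent} if there is an unbounded set on which each group element has bounded displacement. We use the following splitting theorem of Monod.

\begin{proposition}[{\cite[Theorem 9]{M}}]\label{prop:monod}
If an action of $G_1\times G_2$ on a CAT(0) space is not evanescent, then there is a nonempty invariant closed convex subset which splits equivariantly and isometrically as a product $X_1\times X_2$ of $G_i$-spaces $X_i$.
\end{proposition}

In finite dimension, evanescence can be removed without changing the profile. The argument is a variant of the usual passage to the transverse space of a fixed point at infinity, compare \cite{CL}.

\begin{lemma}\label{lem:red}
Let a finitely generated group $H$ act on a finite-dimensional CAT(0) space $X$. Then there are a non-evanescent action of $H$ on a CAT(0) space $X'$ and an action by translations on some $\R^m$, $m\geq 0$, such that $X'\times\R^m$ has the same profile as $X$.

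Moreover, if $(h_i;\rho_i)_i$ is feasible and the $h_i$ generate $H$, then some point $x\in X'\times\R^m$ satisfies $d(x,h_ix)\leq\rho_i$ for all $i$.
\end{lemma}

\begin{proof}
Suppose that the action on $X$ is evanescent. Fix $o\in X$ and choose points $x_j$ with $d(o,x_j)\to\infty$ and $\sup_jd(x_j,hx_j)<\infty$ for each $h\in H$. Choose $\tau_j\in(0,1)$ with $\tau_j\to0$ and $\tau_jd(o,x_j)\to\infty$. For $y\in X$, let $y_j\in[y,x_j]$ be the point at distance $\tau_jd(y,x_j)$ from $y$. Convexity gives
\[
d(y_j,o_j)\leq d(y,o),\qquad \limsup_j d(y_j,hy_j)\leq d(y,hy).
\]
Hence $H$ acts on an ultralimit $X_\omega$ of the pointed spaces $(X,o_j)$, and every family feasible in $X$ is feasible in $X_\omega$. The converse follows from the definition of an ultralimit.

The segments $[o,x_j]$ converge to a complete geodesic in $X_\omega$ on which each $h$ has bounded displacement. So $H$ fixes its two ends and preserves its parallel set $X_1\times\R$. It acts there diagonally, and by translations on the second factor. This parallel set has the same profile as $X$.

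If the action on $X_1$ is evanescent, repeat the construction with $X_1$, and so on. Translations have constant displacement, so all the spaces $X_m\times\R^m$ obtained in this way have the same profile. Each embeds in an ultralimit of the preceding one. Thus $m\leq\dim X$, and the process stops.

For the last assertion, consider for $\eta>0$ the set of points in $X'\times\{0\}$ which each $h_i$ moves by at most $\rho_i+\eta$. These sets are nonempty, closed, convex and nested. They are bounded, since the $h_i$ generate and the action on $X'$ is not evanescent. Such a family has a common point \cite[Theorem 14]{M}.
\end{proof}

\begin{proposition}\label{prop:diag}
Let $G$ be finitely generated with $\Hom(G,\R)=0$, and let $G\times G$ act on a finite-dimensional CAT(0) space. Let $e,e',\delta:G\to G\times G$ be the inclusions of the first factor, the second factor and the diagonal. If $\D(e)=\sqrt j\,\D(e')$ for some $j>0$, then $\D(\delta)=\sqrt{j+1}\,\D(e')$.
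\end{proposition}

\begin{proof}
The translation action in Lemma~\ref{lem:red} is trivial here. By that lemma and Proposition~\ref{prop:monod}, we may assume that the action is a product action on $X_1\times X_2$. Then $\D(e)$ and $\D(e')$ are the profiles of $X_1$ and $X_2$. Pythagoras' theorem gives $\sqrt{j+1}\,\D(e')\subset\D(\delta)$.

Conversely, take a point $x=(x_1,x_2)$ and finitely many $g_i\in G$. Write $d(x_1,g_ix_1)=\sqrt j\,p_i$ and $d(x_2,g_ix_2)=q_i$. The families $(g_i;p_i)_i$ and $(g_i;q_i)_i$ both belong to $\D(e')$. By convexity, so does the family with bounds
\[
\frac{jp_i+q_i}{j+1}\leq\sqrt{\frac{jp_i^2+q_i^2}{j+1}}=\frac{d(x,\delta(g_i)x)}{\sqrt{j+1}}.
\]
This gives the reverse inclusion.
\end{proof}

\subsection{Gluing and mirror systems}

We shall use the equivariant gluing theorem in the following form.

\begin{proposition}[{\cite[II.11.18 and II.11.21]{BH}}]\label{prop:glue}
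Let $G_1,G_2,\Lambda$ act geometrically on proper CAT(0) spaces $Y_1,Y_2,Z$. Suppose that monomorphisms $\Lambda\to G_i$ and equivariant isometric embeddings $Z\to Y_i$ are given. Then $G_1*_\Lambda G_2$ has a model which contains each $Y_i$ equivariantly as a closed convex subset. If $G_1=G_2$ and $Y_1=Y_2$, the same holds for the associated HNN extension.
\end{proposition}

The model consists of copies of the $Y_i$, joined by copies of $Z\times[0,1]$ in the pattern of the Bass--Serre tree. No assumption on dimension is involved.

\begin{definition}
A \emph{mirror system} $(B,A,I)$ consists of a geometric action of a group $A$ on a proper CAT(0) space $B$, a free $A$-set $I$ with finitely many orbits, and pairwise disjoint nonempty compact convex sets $M_i\subset B$, $i\in I$, with $hM_i=M_{hi}$ for $h\in A$.
\end{definition}

Let $W_I$ be the free product of groups $\langle s_i\rangle\cong\Z/2$, $i\in I$. We associate to the mirror system the group $W_I\rtimes A$ and the space
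\[
U=(W_I\times B)/\sim,\qquad (ws_i,x)\sim(w,x)\quad\text{for }x\in M_i,
\]
with its path metric. The group is the free product of $A$ and one copy of $\Z/2$ for each orbit in $I$. It acts by $(w',h)[w,x]=[w'h(w),hx]$.

The space $U$ is a tree of copies of $B$ glued along compact convex sets. The mirrors in $B$ are locally finite and uniformly separated, so a ball in $U$ meets only finitely many of these copies. Hence $U$ is proper, and it is CAT(0) by Reshetnyak's gluing theorem \cite[II.11.1]{BH}. The group permutes the copies transitively with stabilizer $A$, so its action is geometric.

\begin{lemma}\label{lem:mirror}
Let $(B',A',I')$ and $(B,A,I)$ be mirror systems, and let $\psi:A'\to A$ be a monomorphism. Let $f:B'\to B$ be a similarity of ratio $\lambda$ and $\nu:I'\to I$ an injection, both $\psi$-equivariant. Suppose that, for each $i\in I'$, we have $f(M'_i)\subset M_{\nu(i)}$ and the nearest point projection $p:B\to f(B')$ maps $M_{\nu(i)}$ into $f(M_i')$.

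Then $s_i\mapsto s_{\nu(i)}$ extends $\psi$ to a monomorphism $W_{I'}\rtimes A'\to W_I\rtimes A$, and $f$ extends to an equivariant similarity $U'\to U$ of ratio $\lambda$.
\end{lemma}

\begin{proof}
The assertion about groups is clear. After rescaling we may assume that $\lambda=1$. Let $\theta:W_I\to W_{I'}$ send $s_{\nu(i)}$ to $s_i$ and all other generators to $1$. By the hypotheses, the maps
\[
[w,x]\mapsto[\nu(w),f(x)]\qquad\text{and}\qquad[w,x]\mapsto[\theta(w),f^{-1}p(x)]
\]
are well defined. They are 1-Lipschitz on each copy of $B'$, respectively $B$, and hence globally. The second is a left inverse of the first, so the first is an isometric embedding.
\end{proof}

The conditions on the mirrors hold automatically if $f(M_i')=M_{\nu(i)}$.

\section{Configurations of similar convex subsets}

\subsection{Making similarities persist}\label{sec:sim}

Let $G$ act geometrically on a proper CAT(0) space $Y$.

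\begin{definition}
A \emph{similarity relation of ratio} $\lambda$ in $Y$ is a pair of monomorphisms $\alpha,\beta:\Lambda\to G$ for which there exist a geometric action of $\Lambda$ on a proper CAT(0) space $Z$, an $\alpha$-equivariant isometric embedding $Z\to Y$, and a $\beta$-equivariant similarity $Z\to Y$ of ratio $\lambda$.

An action of $G$ on another CAT(0) space \emph{respects} the relation if its profile satisfies $\D(\beta)=\lambda\D(\alpha)$.
\end{definition}

Suppose that $\Hom(G,\R)=0$, and that we are given finitely many similarity relations whose ratios have the form $\sqrt m$ with integers $1\leq m\leq N$. For $1\leq j\leq N$, consider the product action of
\[
P_j=G\times G\qquad\text{on}\qquad(\sqrt j\,Y)\times Y .
\]
Let $e_j,e_j',\delta_j:G\to P_j$ be the inclusions of the factors and of the diagonal. Their images preserve convex subsets which are equivariantly isometric to $\sqrt j\,Y$, $Y$ and $\sqrt{j+1}\,Y$, respectively.

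We define $\Ga$ as the multiple HNN extension of $P_1*\dots*P_N$ whose stable letters conjugate

\smallskip
\textbf{(i)} $e_j'$ to $e_1$, for $j<N$;

\textbf{(ii)} $\delta_j$ to $e_{j+1}$, for $j<N$;

\textbf{(iii)} $e_1\circ\beta$ to $e_m\circ\alpha$, for each given relation $(\alpha,\beta)$ of ratio $\sqrt m$.
\smallskip

In each case, the two subgroups act geometrically on equivariantly isometric convex subsets. These are copies of $Y$ in (i), of $\sqrt{j+1}\,Y$ in (ii), and of $\sqrt m\,Z$ in (iii). Repeated application of Proposition~\ref{prop:glue} shows that $\Ga$ is a CAT(0) group. We regard $G$ as a subgroup of $\Ga$ by means of $e_1$.

Now let $\Ga$ act on a finite-dimensional CAT(0) space. By (i), we have $\D(e_j')=\D(e_1)$ for $j<N$. Condition (ii) and Proposition~\ref{prop:diag} then give $\D(e_j)=\sqrt j\,\D(e_1)$ for all $j\leq N$, by induction. Finally, (iii) yields
\[
\D(e_1\circ\beta)=\D(e_m\circ\alpha)=\sqrt m\,\D(e_1\circ\alpha).
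\]
This establishes the following result.

\begin{theorem}[Persistence of similarities]\label{thm:sim}
Let $G$ act geometrically on a proper CAT(0) space $Y$, and suppose that $\Hom(G,\R)=0$. Consider finitely many similarity relations in $Y$ whose ratios are square roots of positive integers. Then $G$ embeds in a CAT(0) group $\Ga$ such that every action of $\Ga$ on a finite-dimensional CAT(0) space, restricted to $G$, respects all these relations.
\end{theorem}

\subsection{A rigid product of a tree and a line}\label{sec:rigid}

Next we describe relations which determine a piece of geometry completely. It will serve to measure distances in the example.

Let $F$ be the free group on $a,b,c$, and let $T$ be its Cayley tree with edges of length 1. The group $F\times\Z$ acts on $T\times\R$. We identify it with the orbit of $(1,0)$ and write $t=(1,1)$ for the generator of $\Z$. Taking the points of this orbit as mirrors, we obtain a mirror system with group
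\[
K=(F\times\Z)*\langle r\rangle,\qquad r^2=1.
\]
We denote its space by $Y_K$. The involution at the mirror $u\in F\times\Z$ is $r_u=uru^{-1}$. We write $d_0$ for the metric on $T\times\R$, and $\|u\|=d_0((1,0),u)$.

Consider the following pairs of monomorphisms $\alpha,\beta:\Lambda\to K$.

\smallskip
\textbf{(K1)} $\Lambda=K$, the map $\alpha$ is the identity, and $\beta$ fixes $r$ and squares each of $a,b,c,t$. The ratio is $2$.

\textbf{(K2)} For each $x\in\{a,b,c\}$: $\Lambda=\langle x,t\rangle*\langle r\rangle$, the map $\alpha$ is the inclusion, and $\beta(x)=x^2t$, $\beta(t)=x^{-1}t^2$, $\beta(r)=r$. The ratio is $\sqrt5$.

\textbf{(K3)} For $w=rr_t$, and for each reduced word $w\in F$ of length two: $\Lambda=\Z$, $\alpha(1)=t^2$ and $\beta(1)=w$. The ratio is $1$.
\smallskip

These are similarity relations in $Y_K$. For (K1), apply Lemma~\ref{lem:mirror} to the similarity of $T\times\R$ which doubles $\R$ and sends an edge labelled $x$ to a path labelled $x^2$. For (K2), let $E_x$ be the product of the axis of $x$ in $T$ with $\R$. Identify it with $\mathbb C$, so that $x$ and $t$ translate by $1$ and $i$. Then apply Lemma~\ref{lem:mirror} to the inclusion of $E_x$ and to multiplication by $2+i$. For (K3), note that each of the elements involved translates a geodesic of $Y_K$ by 2.

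\begin{proposition}\label{prop:rigid}
Suppose that an action of $K$ on a finite-dimensional CAT(0) space respects (K1)--(K3), and that $\ell(t)=1$. Then:

(a) the family $(r_u;2\|u\|)_{u\in S}$ is feasible for every finite $S\subset F\times\Z$;

(b) $\ell(r_ur_v)=2d_0(u,v)$ for all $u,v\in F\times\Z$.
\end{proposition}

\begin{proof}
The relations and the conclusions involve only the profile. So we may work in the space $X$ provided by Lemma~\ref{lem:red}.

\emph{Step 1: a base point.} Fix $y\in X$. Applying (K1) $j$ times shows that the elements $a,b,c,t,r$ form a feasible family with the bounds $2^{-j}d(y,x^{2^j}y)$ for $x\in\{a,b,c,t\}$ and $2^{-j}d(y,ry)$ for $r$. By the triangle inequality, $\limsup_j 2^{-j}d(y,x^{2^j}y)\leq\ell(x)$. Hence the bounds $\ell(a),\ell(b),\ell(c),\ell(t),0$ are feasible. By Lemma~\ref{lem:red}, there is a point $o$ with
\[
ro=o,\qquad d(o,xo)=\ell(x)\quad\text{for }x\in\{a,b,c,t\}.
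\]

\emph{Step 2: a copy of $T\times\R$.} The union of the axes of $t$ splits as $X_0\times\R$ and contains $o=(o_0,0)$. The group $F$ preserves it and acts diagonally, by translations on the second factor \cite[II.6.8]{BH}. Let $x\in\{a,b,c\}$. This element is semisimple by Step 1. If it has translation length $\ell_x$ on $X_0$ and shifts $\R$ by $h_x$, then
\[
\ell(x^mt^n)^2=m^2\ell_x^2+(mh_x+n)^2 .
\]
This is a real quadratic form in $m+ni\in\mathbb C$. By (K2), it is invariant under the rotation by $(2+i)/\sqrt5$. The rotation has infinite order, because its square $(3+4i)/5$ is not an algebraic integer. Since $\ell(t)=1$, the form equals $m^2+n^2$. Thus $\ell_x=1$ and $h_x=0$.

Consider the $F$-equivariant map $T\to X_0$ which sends $1$ to $o_0$ and is isometric on edges. For distinct letters $x,x'\in\{a^{\pm1},b^{\pm1},c^{\pm1}\}$, relation (K3) gives
\[
d(xo_0,x'o_0)\geq\ell(x^{-1}x')=2.
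\]
So the map sends geodesics to local geodesics, and is an isometric embedding. We obtain an $(F\times\Z)$-equivariant isometric embedding $T\times\R\to X$ with $(1,0)\mapsto o$, and we identify $T\times\R$ with its image. Since $r_u$ fixes $uo$, we have $d(o,r_uo)\leq2\|u\|$. This proves (a).

\emph{Step 3: the angles at $o$.} Call a point $y\in T\times\R$ \emph{straight} if $o\in[y,ry]$. This is a closed condition. For $y\neq o$ it means that $\angle_o(y,ry)=\pi$, so it depends only on the germ of $[o,y]$ at $o$.

Fix $x\in\{a,b,c\}$ and $j\geq 0$, and let $u\in\langle x,t\rangle$ correspond to $(2+i)^ji$. By (K2) and (K3), we have $\ell(rr_u)=5^{j/2}\ell(rr_t)=2\|u\|$. Therefore
\[
d(uo,ruo)=d(uo,rr_u\,uo)\geq2\|u\|=d(uo,o)+d(o,ruo),
\]
and $uo$ is straight. As $j$ varies, the rays from $o$ through these points have dense union in $E_x$. Hence all points of $E_x$ are straight. Every segment in $T\times\R$ starting at $o$ begins in one of the three flats $E_x$. So all points of $T\times\R$ are straight.

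Let $u\neq v$. By equivariance, the segment $[uo,vo]$ makes the angle $\pi$ with its $r_u$-image at $uo$, and with its $r_v$-image at $vo$. Its translates under $\langle r_u,r_v\rangle$ therefore form a complete geodesic. The element $r_ur_v$ translates this geodesic by $2d_0(u,v)$, which proves (b).
\end{proof}

\section{An example}

We now construct a mirror system on the product of $T$ with a Hilbert cube, together with four similarity relations. Two of them act on the positions of the mirrors by deleting a ternary digit. The other two compare the system with $Y_K$.

Let $\chi:F\to\Z$ be the exponent sum of $a$, and let $\eps:F\to\Z/3$ be the exponent sum of $b$ modulo 3. We represent $\Z/3$ by $\{-1,0,1\}$ and put $\pi=(\chi,\eps)$. We will use the finite index subgroups
\[
F_0=\ker\eps,\qquad F_1=\{h\in F_0:\chi(h)\equiv0\bmod3\},
\]
and the three disjoint $F_1$-invariant sets of vertices
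\[
V_0=\{g\in F:\chi(g)\equiv0\bmod 3\},\qquad
V_\pm=\{g\in F:\chi(g)\equiv\eps(g)\equiv\pm1\bmod3\}.
\]
Define a map $\kappa$ from $\Z\times\Z/3$ to itself by
\[
\kappa(3j,e)=(j,e),\qquad\kappa(3j\pm1,e)=(j,0).
\]
Although $\kappa$ contracts, it is induced by an expanding map of the tree.

\begin{lemma}\label{lem:Phi}
There is a similarity $\Phi:T\to T$ of ratio 7 which maps vertices to vertices and satisfies
\[
\Phi(1)=1,\qquad\pi(\Phi(g))=\kappa(\pi(g)),\qquad\Phi(hg)=\Phi(h)\Phi(g)
\]
for all $g\in F$ and $h\in F_1$. In particular, $\Phi$ restricts to a monomorphism $F_1\to F_0$.
\end{lemma}

\begin{proof}
For $g\in F$ and $x\in\{a,b,c\}$, put $\Delta(g,x)=\kappa\pi(gx)-\kappa\pi(g)$. Since $\kappa(j+3,e)=\kappa(j,e)+(1,0)$, this depends only on $x$ and the coset $F_1g$. Its first coordinate is $0$ or $1$ if $x=a$, and is $0$ otherwise. So there are unique $i\in\{-2,-1,0\}$ and $j\in\{-1,0,1\}$ for which the word
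\[
w(g,x)=x\,c\,a^i\,b^j\,c^{\,4-|i|-|j|}\,x
\]
satisfies $\pi(w(g,x))=\Delta(g,x)$. This word is reduced and has length 7.

Define $\Phi$ by $\Phi(1)=1$ and $\Phi(gx)=\Phi(g)w(g,x)$, and extend it with constant speed along edges. As $w(g,x)$ begins and ends with $x$, the six directions at a vertex have distinct images. Hence $\Phi$ is a similarity of ratio 7. The identity $\pi\Phi=\kappa\pi$ holds by construction. For $h\in F_1$, the map $g\mapsto\Phi(h)^{-1}\Phi(hg)$ satisfies the same recursion as $\Phi$, so it equals $\Phi$.
\end{proof}

Let $J$ be the set of pairs $(k,j)$ with $k\geq0$ and $j\in\Z/3^{k+1}$, and put
\[
Q=\{q\in\ell^2(J):|q_{k,j}|\leq7^{-k}\text{ for all }(k,j)\}.
\]
This convex set is compact, because $\sum_k3^{k+1}49^{-k}<\infty$. The group $F_0$ acts on it isometrically by $(hq)_{k,j}=q_{k,j-\chi(h)}$. For $g\in F$, define a face of $Q$ by
\[
Q_g=\begin{cases}
Q&\text{if }\eps(g)=0,\\
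\{q\in Q:\ q_{k,\,\chi(g)\mp3^k}=\pm7^{-k}\text{ for all }k\geq0\}&\text{if }\eps(g)=\pm1.
\end{cases}
\]
Then $hQ_g=Q_{hg}$ for $h\in F_0$. Thus the diagonal action of $F_0$ on $T\times Q$, with the mirrors $M_g=\{g\}\times Q_g$, $g\in F$, is a mirror system. We denote its group by $H=W_F\rtimes F_0$, its space by $Y_H$, and the involution at $M_g$ by $s_g$.

The cube $Q$ contains smaller copies of itself. Define $\iota:Q\times[-1,1]\to Q$ by
\[
\iota(q,v)_{k,j}=\begin{cases}
v&\text{if }k=0,\ j=0,\\
\mp1&\text{if }k=0,\ j=\pm1,\\
\frac17\,q_{k-1,\,j/3}&\text{if }k\geq1,\ j\equiv0\bmod3,\\
\pm7^{-k}&\text{if }k\geq1,\ j\equiv\pm1\bmod3.
\end{cases}
\]
This is an isometric embedding of $(\frac17Q)\times[-1,1]$.

\begin{lemma}\label{lem:iota}
(a) For $h\in F_1$, we have $h\,\iota(q,v)=\iota(\Phi(h)q,v)$.

(b) For $g\in V_0$, we have $\iota(q,v)\in Q_g$ if and only if $q\in Q_{\Phi(g)}$.

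(c) For $g\in V_\pm$, we have $\iota(q,v)\in Q_g$ if and only if $v=\pm1$. Moreover, $Q_{\Phi(g)}=Q$.
\end{lemma}

\begin{proof}
(a) The shift by $\chi(h)$ preserves $j$ modulo 3, and $\chi(\Phi(h))=\chi(h)/3$.

(b) Here $\chi(\Phi(g))=\chi(g)/3$ and $\eps(\Phi(g))=\eps(g)$. If $\eps(g)=0$, there is nothing to prove. Let $\eps(g)=\pm1$. The equation for $Q_g$ with $k=0$ reads $\iota(q,v)_{0,\mp1}=\pm1$, and always holds. The equation with $k\geq1$ reads
\[
q_{k-1,\,\chi(g)/3\mp3^{k-1}}=\pm7^{-(k-1)}.
\]
These are exactly the equations for $Q_{\Phi(g)}$.

(c) For $k=0$, the index $\chi(g)\mp1$ vanishes modulo 3, so the equation for $Q_g$ reads $v=\pm1$. For $k\geq1$, the index $\chi(g)\mp3^k$ is $\pm1$ modulo 3, so the equation always holds. Finally, $\eps(\Phi(g))=0$.
\end{proof}

By Proposition~\ref{prop:glue}, the free product $H*K$ has a model containing $Y_H$ and $Y_K$. This group is generated by involutions, a finite basis of $F_0\subset H$, and the elements $a,b,c,t\in K$. For each of these generators $g$ of infinite order, we amalgamate an infinite dihedral group by identifying its translation subgroup with $\langle g\rangle$. Proposition~\ref{prop:glue} applies, with $Z$ an axis of $g$. We obtain a group $G$ and a model $Y$ of $G$ which contains $Y_H$ and $Y_K$ equivariantly as convex subsets. Since $G$ is generated by involutions, $\Hom(G,\R)=0$.

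Besides (K1)--(K3), we consider the following four pairs $\alpha,\beta:\Lambda\to G$. In each of them, $\Lambda$ is a subgroup of $H$ and $\alpha$ is the inclusion.

\smallskip
\textbf{(H$_\pm$)} $\Lambda=W_{V_0\cup V_\pm}\rtimes F_1$. The map $\beta:\Lambda\to H$ equals $\Phi$ on $F_1$, and $\beta(s_g)=s_{\Phi(g)}$. The ratio is 7.

\textbf{(H$_0$)} $\Lambda=W_{F_0}\rtimes F_0$. The map $\beta:\Lambda\to K$ sends $h\in F_0$ to $(h,0)$, and $\beta(s_g)=r_{(g,0)}$. The ratio is 1.

\textbf{(H$_*$)} $\Lambda=W_{V_+\cup V_-}\rtimes F_1$. The map $\beta:\Lambda\to K$ sends $h\in F_1$ to $(h,0)$, and $\beta(s_g)=r_{(g,\pm1)}$ for $g\in V_\pm$. The ratio is 1.

\begin{lemma}\label{lem:rel}
These pairs are similarity relations in $Y$ with the stated ratios.
\end{lemma}

\begin{proof}
Write $\Lambda=W_{I'}\rtimes A'$ as in the list. In each case, we define a subset $Q'\subset Q$ and a similarity $f$ on $B'=T\times Q'$ as follows:
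\[
\begin{array}{lll}
(\mathrm H_\pm):&Q'=\iota(Q\times\{\pm1\}),&f(x,\iota(q,\pm1))=(\Phi(x),q)\in T\times Q;\\[2pt]
(\mathrm H_0):&Q'=\{0\},&f(x,0)=(x,0)\in T\times\R;\\[2pt]
(\mathrm H_*):&Q'=\iota(\{0\}\times[-1,1]),&f(x,\iota(0,v))=(x,v)\in T\times\R.
\end{array}
\]
The map $f$ has the stated ratio. By Lemmas~\ref{lem:Phi} and~\ref{lem:iota}(a), and since $F_0$ fixes $0\in Q$, the set $B'$ is $A'$-invariant and $f$ is $\beta|_{A'}$-equivariant. For $g\in I'$, put $M'_g=M_g\cap B'$. By Lemma~\ref{lem:iota}(b),(c), and since $Q_g=Q$ for $g\in F_0$, this set is respectively
\[
\{g\}\times\iota(Q_{\Phi(g)}\times\{\pm1\}),\qquad\{(g,0)\},\qquad\{(g,\iota(0,\pm1))\}\ \text{ for }g\in V_\pm .
\]
In particular it is nonempty, so $(B',A',I')$ is a mirror system with group $\Lambda$. Let $Z$ be its space. In all cases, $f$ maps $M'_g$ onto the mirror of $\beta(s_g)$. By Lemma~\ref{lem:mirror}, $\beta$ is a monomorphism and $f$ extends to a $\beta$-equivariant similarity $Z\to Y$.

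It remains to apply the same lemma to the inclusion $B'\subset T\times Q$. Both $Q'$ and $Q_g$ are obtained from $Q$ by prescribing some coordinates and leaving the others free. The nearest point projection $Q\to Q'$ resets the coordinates prescribed for $Q'$. For $g\in I'$ the two prescriptions are compatible, since $Q_g\cap Q'\neq\emptyset$. So the projection to $B'$ maps $M_g$ into $M'_g$, and we get an $\alpha$-equivariant isometric embedding $Z\to Y$.
\end{proof}

Let $\Ga\supset G$ be the CAT(0) group constructed in Section~\ref{sec:sim} from (K1)--(K3), (H$_\pm$), (H$_0$) and (H$_*$), with $N=49$.

\begin{claim}\label{cl:zero}
In every action of $\Ga$ on a finite-dimensional CAT(0) space $X$, we have $\ell(t)=0$.
\end{claim}

\begin{proof}
Otherwise we may rescale $X$ so that $\ell(t)=1$. By Theorem~\ref{thm:sim}, the action respects all our relations. In particular, Proposition~\ref{prop:rigid} applies. For $k\geq0$, put
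\[
g_k^\pm=a^{\pm3^k}b^{\pm1},\qquad s_k^\pm=s_{g_k^\pm},\qquad L_k=3^k+1 .
\]
In $T$, the two vertices $g_k^\pm$ have distance $L_k$ from $1$ and distance $2L_k$ from each other. By Lemma~\ref{lem:Phi},
\[
\pi(\Phi^j(g_k^\pm))=\begin{cases}(\pm3^{k-j},\pm1)&\text{if }j\leq k,\\(0,0)&\text{if }j>k.\end{cases}
\]
Hence
\begin{equation}\label{eq:orbit}
\Phi^j(g_k^\pm)\in V_0\ \text{ for }j\neq k,\qquad
\Phi^k(g_k^\pm)\in V_\pm,\qquad
\Phi^j(g_k^\pm)\in F_0\ \text{ for }j>k.
\end{equation}
We will apply Lemma~\ref{lem:cube} to the convex sets
\[
A_k^\pm=\Big\{x\in X:\ d(x,s_k^\pm x)<2\sqrt{L_k^2+49^{-k}}\Big\}.
\]

First consider the pair $s_k^+,s_k^-$. By \eqref{eq:orbit}, we can apply (H$_+$) to it $k$ times, and then apply (H$_*$). This carries it to the pair $r_{u_+},r_{u_-}$, where $u_\pm=(\Phi^k(g_k^\pm),\pm1)$. Proposition~\ref{prop:rigid}(b) gives
\[
\ell(s_k^+s_k^-)=7^{-k}\cdot2\sqrt{(2\cdot7^kL_k)^2+2^2}=4\sqrt{L_k^2+49^{-k}} .
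\]
Every $x\in X$ satisfies $\ell(s_k^+s_k^-)\leq d(x,s_k^+x)+d(x,s_k^-x)$. Therefore $A_k^+\cap A_k^-=\emptyset$.

Now fix $n$ and signs $\sigma_0,\dots,\sigma_{n-1}$. For $0\leq j\leq n$, consider the family
\[
\mathcal S_j=\big(s_{\Phi^j(g_k^{\sigma_k})}\,;\ 2\cdot7^jL_k\big)_{0\leq k<n}.
\]
The vertices $\Phi^n(g_k^{\sigma_k})$ lie in $F_0$ and have distance $7^nL_k$ from $1$. So $\mathcal S_n$ is feasible, by (H$_0$) and Proposition~\ref{prop:rigid}(a). For $j<n$, all vertices occurring in $\mathcal S_j$ lie in $V_0\cup V_{\sigma_j}$, by \eqref{eq:orbit}. Relation (H$_{\sigma_j}$) thus shows that $\mathcal S_j$ is feasible if $\mathcal S_{j+1}$ is. Hence $\mathcal S_0=(s_k^{\sigma_k};2L_k)_{k<n}$ is feasible, and it follows that $\bigcap_{k<n}A_k^{\sigma_k}\neq\emptyset$.

By Lemma~\ref{lem:cube}, $\dim X\geq n$ for every $n$, a contradiction.
\end{proof}

\begin{claim}\label{cl:tf}
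The element $t$ lies in a torsion-free finite index subgroup $\Ga_0\subset\Ga$ of geometric dimension 4.
\end{claim}

\begin{proof}
We use the standard fact that a group acting on a tree without inversions has cohomological dimension at most $n$ if the vertex stabilizers have $\cd\leq n$ and the edge stabilizers have $\cd\leq n-1$; see \cite[Chapter VIII]{Bro}.

By construction, $G$ is the fundamental group of a finite tree of groups. The vertex groups are $F_0$, $F\times\Z$, copies of $\Z/2$ and infinite dihedral groups, and the edge groups are trivial or infinite cyclic. Let $\sgn:G\to\Z/2$ be trivial on $F_0$ and $F\times\Z$, and nontrivial on all involutions in the other vertex groups. Its kernel $G_0$ acts on the Bass--Serre tree. The vertex stabilizers are free or isomorphic to $F\times\Z$, so $\cd G_0\leq2$.

Each of our relations satisfies $\sgn\circ\alpha=\sgn\circ\beta$. Map each $P_j=G\times G$ to $(\Z/2)^2$ by $\sgn\times\sgn$. Then $e_j(g)$, $e_j'(g)$ and $\delta_j(g)$ go to $\sgn(g)$ times $(1,0)$, $(0,1)$ and $(1,1)$, respectively. Since $GL_2(\Z/2)$ is transitive on nonzero vectors, we can send the stable letters to suitable matrices and obtain a homomorphism
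\[
\Ga\to(\Z/2)^2\rtimes GL_2(\Z/2).
\]
Its kernel $\Ga_0$ has finite index and contains $t$.

View $\Ga$ as the fundamental group of a graph of groups with vertex groups $P_j$. Then $\Ga_0$ acts on the Bass--Serre tree with vertex stabilizers isomorphic to $G_0\times G_0$, and with edge stabilizers isomorphic to subgroups of $G_0$. Hence $\cd\Ga_0\leq4$, and in particular $\Ga_0$ is torsion-free. As $G_0\times G_0$ contains $\Z^4$, we have $\cd\Ga_0=4$. By the Eilenberg--Ganea theorem \cite[VIII.7]{Bro}, the geometric dimension is also 4.
\end{proof}

We can now deduce the result stated in the introduction.

\begin{maintheorem}
There exist a torsion-free CAT(0) group $\Ga_0$ of geometric dimension 4 and a nontrivial element $t\in\Ga_0$ which has translation length zero in every isometric action of $\Ga_0$ on a finite-dimensional complete CAT(0) space. In particular, $\Ga_0$ has infinite CAT(0) dimension, and no model of $\Ga_0$ is finite-dimensional or geodesically complete.
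\end{maintheorem}

\begin{proof}
The group $\Ga_0$ of Claim~\ref{cl:tf} is CAT(0), since it has finite index in $\Ga$. Let it act on a finite-dimensional CAT(0) space $X$. Then $\Ga$ acts on the space of $\Ga_0$-equivariant maps $\Ga\to X$, which is a product of $[\Ga:\Ga_0]$ copies of $X$. By Claim~\ref{cl:zero}, $t$ has translation length zero on this product. Evaluation at $1$ is a $\Ga_0$-equivariant 1-Lipschitz map to $X$, so $t$ has translation length zero on $X$.

If $t$ is semisimple, it therefore fixes a point. Since $t$ has infinite order, the action is then not proper. Geometric actions are semisimple \cite[II.6.10]{BH}, so no model of $\Ga_0$ is finite-dimensional.

Finally, we recall the well-known reason why a geodesically complete model is finite-dimensional. By properness and cocompactness, there is a number $C$ such that each closed unit ball is covered by $C$ closed balls of radius $1/2$. For $0<\rho\leq1$, the geodesic contraction $\overline B(x,1)\to\overline B(x,\rho)$ is $\rho$-Lipschitz, and it is onto by geodesic completeness. So each closed ball of radius $\rho\leq1$ is covered by $C$ closed balls of radius $\rho/2$. The Hausdorff dimension, and hence the dimension, is at most $\log_2C$. Thus no model of $\Ga_0$ is geodesically complete.
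\end{proof}

\begin{remark}
The same proof applies to every finite index subgroup of $\Ga_0$, with $t$ replaced by a power. Hence no such subgroup embeds in a group which acts properly and semisimply on a finite-dimensional CAT(0) space. The construction depends on product subgroups, and it says nothing about the corresponding questions for hyperbolic CAT(0) groups.
\end{remark}

\begin{thebibliography}{BroX}

\bibitem[BL]{BL} A.~Bartels, W.~L\"uck, \emph{Geodesic flow for CAT(0)-groups}, Geom. Topol. 16 (2012).

\bibitem[BC]{BC} N.~Brady, J.~Crisp, \emph{Two-dimensional Artin groups with CAT(0) dimension three}, Geom. Dedicata 94 (2002).

\bibitem[Br]{Br} M.~Bridson, \emph{Length functions, curvature and the dimension of discrete groups}, Math. Res. Lett. 8 (2001).

\bibitem[BH]{BH} M.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Bro]{Bro} K.~Brown, \emph{Cohomology of groups}, Springer, 1982.

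\bibitem[CL]{CL} P.-E.~Caprace, A.~Lytchak, \emph{At infinity of finite-dimensional CAT(0) spaces}, Math. Ann. 346 (2010).

\bibitem[D]{D} M.~Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. 117 (1983).

\bibitem[E]{E} R.~Engelking, \emph{Dimension theory}, North-Holland, 1978.

\bibitem[F]{F} B.~Farb, \emph{Group actions and Helly's theorem}, Adv. Math. 222 (2009).

\bibitem[GO]{GO} R.~Geoghegan, P.~Ontaneda, \emph{Boundaries of cocompact proper CAT(0) spaces}, Topology 46 (2007).

\bibitem[J]{J} K.~Jankiewicz, \emph{Lower bounds on cubical dimension of $C'(1/6)$ groups}, arXiv:1901.00930.

\bibitem[K]{K} B.~Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999).

\bibitem[KO]{KO} R.~Kropholler, C.~O'Donnell, \emph{Groups with arbitrary cubical dimension gap}, arXiv:1912.05055.

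\bibitem[LM]{LM} I.~Leary, A.~Minasyan, \emph{Commensurating HNN extensions: nonpositive curvature and biautomaticity}, Geom. Topol. 25 (2021).

\bibitem[L]{L} A.~Lytchak, \emph{Rigidity of spherical buildings and joins}, Geom. Funct. Anal. 15 (2005).

\bibitem[M]{M} N.~Monod, \emph{Superrigidity for irreducible lattices and geometric splitting}, J. Amer. Math. Soc. 19 (2006).

\bibitem[MP]{MP} N.~Monod, P.~Py, \emph{An exotic deformation of the hyperbolic space}, Amer. J. Math. 136 (2014).

\bibitem[R]{R} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).

\bibitem[St]{St} S.~Stadler, \emph{An obstruction to the smoothability of singular nonpositively curved metrics on 4-manifolds by patterns of incompressible tori}, Geom. Funct. Anal. 25 (2015).

\bibitem[Sw]{Sw} E.~Swenson, \emph{A cut point theorem for CAT(0) groups}, J. Differential Geom. 53 (1999).

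\end{thebibliography}

\end{document}
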